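\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\ori}{or}

\title{Growth of the simplicial volume of products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
The simplicial volume $\|M\|$ of a closed oriented manifold was defined by M.~Gromov in \cite{gromov}: it counts, with real weights, the simplices needed to represent the fundamental class. For a product $M=M_1\times\cdots\times M_k$ of manifolds of dimensions $m_1,\ldots,m_k$ with sum $N$, his estimates read
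\begin{equation}\label{gromov}
\prod_j\|M_j\|\le\|M\|\le\frac{N!}{m_1!\cdots m_k!}\prod_j\|M_j\|.
\end{equation}

Locating $\|M\|$ in this range is an open problem even when the factors are hyperbolic surfaces. M.~Bucher proved that the ratio $\|M\|/\prod\|M_j\|$ equals $3/2$ for two surfaces \cite{b1} and improved \eqref{gromov} when one of two factors is a surface \cite{b2}. For $k$ surfaces, \eqref{gromov} places $\|M\|/|\chi(M)|$ between $2^k$ and $(2k)!$, and iterating these improvements changes the bounds by exponential factors. The same is true of the triangulations of cubes found by D.~Orden and F.~Santos \cite{os}. To my knowledge, no upper bound of smaller order was available.

We determine here the order of growth. For a product $M$ of $k$ hyperbolic surfaces we prove
$$5^{-k}\,k!\,|\chi(M)|\le\|M\|\le(8\pi)^k\,k!\,|\chi(M)|,$$
and for any closed negatively curved manifold $X$ of dimension $m$ we prove
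$$\|X^k\|=(k!)^{m/2}e^{O(k)}.$$
Both sides of \eqref{gromov} are in fact improved for arbitrary manifolds. On the right, the multinomial coefficient may be replaced by $\pi^N$ times its square root. On the left, one always gains a factor $3/2$ when there are two manifolds, which is optimal, and a power of $k!$ when there are $k$ manifolds of the same dimension. We do not obtain the exact simplicial volume of a product of three or more surfaces, nor the constant hidden in $e^{O(k)}$.

Each estimate reduces to an integral over a single cell. For the upper bound, which is the main point, we triangulate a product of simplices at random, with a law for which the mean number of simplices is an explicit integral. For the lower bounds, we place an explicit closed form on every singular simplex. In negative curvature and dimension at least 3, the form is supplied by the barycenter method of G.~Besson, G.~Courtois and S.~Gallot \cite{bcg}, which was applied to products by C.~Connell and B.~Farb \cite{cf} and to simplices by J.-F.~Lafont and B.~Schmidt \cite{ls}: in that case we only keep track of the constants. This method degenerates for surfaces. L.~Merlin \cite{merlin} treats the related minimal entropy problem for their products with a calibration; we use instead a form built from a geodesic lamination.

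Section 2 collects standard facts on simplicial volume and simplicial forms. The random triangulation is studied in Section 3 and the forms are constructed in Section 4. In Section 5 we assemble these local objects into a cycle and a cocycle of the product. Section 6 contains the theorems, the case of two factors and the example of surfaces.

\section{Generalities on the simplicial volume}

\subsection{Definition and duality}
All manifolds whose simplicial volume we consider are smooth, closed, connected, oriented and of positive dimension. The norm of a real singular chain $\sum a_\sigma\sigma$ is $\sum|a_\sigma|$, and $\|M\|$ is the infimum of the norms of the cycles representing $[M]$. The infimum is the same if one uses only smooth simplices.

A top degree cocycle $a$ satisfies $|\langle a,[M]\rangle|\le\|a\|_\infty\|M\|$. Conversely, the Hahn-Banach theorem provides a cocycle with $\|a\|_\infty\le1$ and $\langle a,[M]\rangle=\|M\|$, see \cite{gromov}.

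Let $\Sigma=\Gamma\backslash\mathbb H^2$ be a hyperbolic surface, so that $\|\Sigma\|=2|\chi(\Sigma)|$. Fix $\xi\in\partial\mathbb H^2$ and a set $D\subset\mathbb H^2$ meeting each orbit once. If a lift of a singular simplex has its $i$-th vertex in $\gamma_iD$, we put $\xi_i=\gamma_i\xi$. These points are well defined up to the diagonal action of $\Gamma$. Their cyclic orientation $\ori(\xi_0,\xi_1,\xi_2)\in\{0,\pm1\}$ is the signed area of an ideal triangle divided by $\pi$. It defines a cocycle with $\langle\ori,[\Sigma]\rangle=2|\chi(\Sigma)|$.

\subsection{Simplicial forms}\label{forms}
Let $\Delta^N=\{t\in\R^{N+1}:t_i\ge0,\ \sum t_i=1\}$. A \emph{simplicial $m$-form} $\omega$ on $M$ assigns to each singular simplex $\sigma:\Delta^N\to M$, of any dimension, a smooth $m$-form $\omega_\sigma$ on $\Delta^N$, compatibly with restriction to faces. When all the $\omega_\sigma$ are closed, $\sigma\mapsto\int_{\Delta^m}\omega_\sigma$ is a cocycle. By the simplicial de Rham theorem \cite[Chapter 2]{dupont}, the exterior product of closed simplicial forms corresponds to the cup product of their classes. If $m=\dim M$, the value of this cocycle on $[M]$ will be called the \emph{period} of $\omega$.

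\subsection{The Fisher metric}
The interior of $\Delta^N$ carries the Fisher metric $\sum\d t_i^2/t_i$. The map $t\mapsto(2\sqrt{t_i})$ identifies it with an orthant of the sphere of radius 2. The induced scalar product of 1-forms is
\begin{equation}\label{fisher}
\Big\langle\sum u_i\d t_i,\sum v_i\d t_i\Big\rangle=\sum t_iu_iv_i-\sum t_iu_i\sum t_iv_i,
\end{equation}
and the total volume is
$$b_N=\int_{\Delta^N}\frac{\d t_1\cdots\d t_N}{\sqrt{t_0\cdots t_N}}=\frac{\pi^{(N+1)/2}}{\Gamma(\frac{N+1}{2})}.$$
The numbers $q_N=b_N\sqrt{N!}/\pi^N$ satisfy $q_1=1$, $q_2=2\sqrt2/\pi<1$ and $q_{N+2}/q_N=\frac2\pi\sqrt{\frac{N+2}{N+1}}<1$. Hence
\begin{equation}\label{bn}
b_N\le\pi^N/\sqrt{N!}.
\end{equation}

\section{The triangulation of a polytope}

\subsection{Random heights}
Let $A\subset\R^N$ be a finite set whose convex hull $P$ has dimension $N$. Given heights $(h_v)_{v\in A}$, project to $P$ the upper faces of the convex hull of the points $(v,h_v)$. For heights outside a finite union of hyperplanes, the result is a triangulation of $P$, called regular, see \cite{drs}. An affinely independent subset $S\subset A$ with $N+1$ elements spans one of its simplices if and only if there is $(\theta,s)\in\R^N\times\R$ such that
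\begin{equation}\label{cell}
h_v=s-\langle\theta,v\rangle\ \text{ for }v\in S,\qquad h_v<s-\langle\theta,v\rangle\ \text{ for }v\notin S.
\end{equation}

We take the $h_v$ independent, with the Gumbel distribution function $\exp(-e^{-h})$. It is a classical property of this law \cite{mcf} that the maximum of $h_v+\langle\theta,v\rangle$ is reached at $v$ with probability
$$p_\theta(v)=e^{\langle\theta,v\rangle}/Z(\theta),\qquad Z(\theta)=\sum_{w\in A}e^{\langle\theta,w\rangle}.$$
We need the analogous formula for a maximum reached $N+1$ times. It resembles the integral formulas which count zeros of random polynomials \cite{ek}. Denote by $C_\theta$ the covariance matrix of the probability measure $p_\theta$ on $\R^N$.

\begin{proposition}\label{random}
The polytope $P$ has a triangulation whose number of $N$-simplices is at most
$$\sqrt{\frac{N!}{N+1}}\int_{\R^N}\sqrt{\det C_\theta}\,\d\theta.$$
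\end{proposition}
\begin{proof}
For $v\in A$, set $\hat v=(1,v)\in\R^{N+1}$. Let $D(v_0,\ldots,v_N)=|\det(\hat v_0,\ldots,\hat v_N)|$. If $S$ is as above, the equalities in \eqref{cell} define a linear change of variables from $(\theta,s)$ to $(h_v)_{v\in S}$, with Jacobian $D(S)$.

At the point $s-\langle\theta,v\rangle$, the Gumbel distribution function equals $\exp(-e^{-s}e^{\langle\theta,v\rangle})$, and the density is this number multiplied by $e^{-s}e^{\langle\theta,v\rangle}$. Hence $S$ spans a simplex of the triangulation with probability
$$D(S)\int_{\R^N}\int_\R e^{-(N+1)s}\exp\big(-e^{-s}Z(\theta)\big)\prod_{v\in S}e^{\langle\theta,v\rangle}\,\d s\,\d\theta.$$
The substitution $u=e^{-s}Z(\theta)$ turns this into
$$N!\,D(S)\int_{\R^N}\prod_{v\in S}p_\theta(v)\,\d\theta.$$
Let $T$ be the number of $N$-simplices. We sum over $S$, observing that each $S$ has $(N+1)!$ orderings and that $D$ vanishes on affinely dependent tuples. This gives
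$$\E(T)=\frac1{N+1}\int_{\R^N}\E_\theta\big(D(X_0,\ldots,X_N)\big)\,\d\theta,$$
where under $\E_\theta$ the points $X_i$ are independent with law $p_\theta$.

By the Cauchy-Binet formula,
\begin{align*}
\E_\theta(D^2)&=(N+1)!\sum_SD(S)^2\prod_{v\in S}p_\theta(v)\\
&=(N+1)!\det\Big(\sum_{v\in A}p_\theta(v)\hat v\hat v^{\mathsf T}\Big)=(N+1)!\det C_\theta,
\end{align*}
the last equality being obtained by taking the Schur complement of the upper left entry. As $\E_\theta(D)\le\sqrt{\E_\theta(D^2)}$, the mean of $T$ is at most the announced bound, and so is $T$ for some generic choice of heights.
\end{proof}

\subsection{Products of simplices}
\begin{proposition}\label{prism}
Let $N=m_1+\cdots+m_k$. The polytope $\Delta^{m_1}\times\cdots\times\Delta^{m_k}$ has a triangulation with at most $\sqrt{N!/(N+1)}\;b_{m_1}\cdots b_{m_k}$ simplices of dimension $N$.
\end{proposition}
\begin{proof}
When $A$ is a product, $p_\theta$ is a product measure and $C_\theta$ is block diagonal. The integral of Proposition \ref{random} is then the product of the integrals of the factors.

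It remains to consider $A=\{0,e_1,\ldots,e_m\}\subset\R^m$. Write $p_0,\ldots,p_m$ for the values of $p_\theta$. Then $C_\theta=(p_i\delta_{ij}-p_ip_j)_{1\le i,j\le m}$ has determinant $p_0\cdots p_m$. It is also the differential of the diffeomorphism $\theta\mapsto(p_1,\ldots,p_m)$ from $\R^m$ onto the open simplex. Therefore
$$\int_{\R^m}\sqrt{\det C_\theta}\,\d\theta=\int_{\Delta^m}\frac{\d p_1\cdots\d p_m}{\sqrt{p_0\cdots p_m}}=b_m.\qedhere$$
\end{proof}

\begin{remark}
If all the $m_j$ equal 1, the polytope is the $N$-cube and the bound is less than $\pi^N\sqrt{N!}$. The construction of \cite{os} uses $O(0.816^NN!)$ simplices. By Hadamard's inequality, a simplex spanned by vertices of the unit cube has volume at most $N^{N/2}/N!$, so the bound is optimal up to an exponential factor.
\end{remark}

\section{The form of a simplex}

\begin{definition}
A closed simplicial form $\omega$ is \emph{tame} if, for every singular simplex $\sigma$ and at every interior point of its domain, $\omega_\sigma$ is an exterior product of 1-forms and has norm at most 1 for the Fisher metric.
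\end{definition}

\subsection{Negative curvature in dimension at least 3}
We use the following inequality from \cite[Appendice B]{bcg}: if $m\ge3$ and $H$ is a positive definite symmetric $m\times m$ matrix of trace 1, then
\begin{equation}\label{bcg}
\frac{\sqrt{\det H}}{\det(1-H)}\le\Big(\frac{\sqrt m}{m-1}\Big)^m\le1.
\end{equation}
The left side increases with the eigenvalues of $H$, so \eqref{bcg} also holds for positive semidefinite matrices of trace less than 1.

\begin{proposition}\label{bary}
A Riemannian manifold $M$ of dimension $m\ge3$ with sectional curvature at most $-1$ has a tame $m$-form of period $\vol(M)$.
\end{proposition}
\begin{proof}
On the universal cover $(\widetilde M,g)$, set $f_x=\log\cosh d(x,\cdot)$. This function is smooth and $|\d f_x|<1$. The comparison theorem gives $\hess e^{f_x}\ge e^{f_x}g$, that is
$$\hess f_x\ge g-\d f_x\otimes\d f_x>0.$$
Let $x_0,\ldots,x_N$ be the vertices of a lift of $\sigma$. For $t\in\Delta^N$, the proper function $\sum t_if_{x_i}$ has a unique minimum $F(t)$, which is nondegenerate and depends smoothly on $t$. The map $F$ is equivariant and compatible with faces, and so is the geodesic homotopy from $F$ to the lift of $\sigma$. Hence $\omega_\sigma=F^*\d\!\vol$ is a closed simplicial form of period $\vol(M)$.

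In an orthonormal frame at $F(t)$, let $u_i$ be the gradient of $f_{x_i}$, let $K$ be the Hessian of $\sum t_if_{x_i}$ and let $H=\sum t_iu_iu_i^{\mathsf T}$. The trace of $H$ is less than 1 and $K\ge1-H$. Differentiating $\sum t_iu_i=0$ gives $K\,\d F=-\sum u_i\d t_i$. So $\omega_\sigma$ is $\pm(\det K)^{-1}$ times the exterior product of the $m$ components of $\sum u_i\d t_i$. By \eqref{fisher}, the Gram matrix of these components is at most $H$. The norm of $\omega_\sigma$ is thus at most $\sqrt{\det H}/\det(1-H)\le1$.
\end{proof}

\subsection{Surfaces}
Let $\Sigma=\Gamma\backslash\mathbb H^2$. Choose a geodesic lamination of $\Sigma$ with finitely many leaves whose complementary regions are ideal triangles, for instance by adding spiralling leaves to a pants decomposition. Let $\lambda$ be its lift to $\mathbb H^2$. It has countably many leaves, so we can choose the point $\xi$ of Section 2 in such a way that no point of $\Gamma\xi$ is an endpoint of a leaf. Each triangle $\tau$ of $\mathbb H^2\setminus\lambda$ cuts the circle at infinity into three cyclically ordered arcs.

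\begin{lemma}\label{median}
\begin{itemize}
\item[(a)] Given a probability measure with finite support in $\Gamma\xi$, at most one triangle has its three arcs of mass less than $1/2$.
\item[(b)] Given three distinct points of $\Gamma\xi$, exactly one triangle has one of them in each of its arcs.
\end{itemize}
\end{lemma}
\begin{proof}
If $\tau\ne\tau'$, the arc of $\tau$ facing $\tau'$ and the arc of $\tau'$ facing $\tau$ cover $\Gamma\xi$, so one of them has mass at least $1/2$. This proves (a), and also uniqueness in (b) by giving mass $1/3$ to each point.

Call the three points $\xi_0,\xi_1,\xi_2$ and let $\gamma$ be the geodesic from $\xi_0$ to $\xi_1$. Since $\lambda$ is closed and no leaf ends at these points, leaves which cross $\gamma$ closer and closer to one of its ends must shrink to that end. Such leaves exist, because $\gamma$ cannot end inside a triangle. Hence the set of leaves separating $\xi_0$ from $\{\xi_1,\xi_2\}$ is nonempty, and its intersection with $\gamma$ is closed and stays away from $\xi_1$. Let $\ell$ be its last element along $\gamma$.

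Leaves close to $\ell$ separate the three points in the same way. So $\ell$ is isolated on the side of $\xi_1$, and it bounds a triangle on that side. The points $\xi_1$ and $\xi_2$ lie behind different sides of this triangle, as otherwise $\ell$ would not be the last element.
\end{proof}

\begin{proposition}\label{surface}
A hyperbolic surface $\Sigma$ has a tame 2-form of period $\frac32|\chi(\Sigma)|$.
\end{proposition}
\begin{proof}
Let $\alpha$ be the Fisher area form of $\Delta^2$ and let $U\subset\Delta^2$ be the open triangle where all coordinates are less than $1/2$. In the spherical model, the complement of $U$ consists of three quarters of caps, each of area $2\pi(1-1/\sqrt2)$. So $U$ has area $2\pi(3/\sqrt2-2)>3/4$. Choose a smooth function $\varphi:\Delta^2\to[0,1]$ with compact support in $U$, invariant under cyclic permutations, such that $\int\varphi\alpha=3/4$.

Let $\sigma$ be a singular $N$-simplex with associated points $\xi_0,\ldots,\xi_N$. For each triangle $\tau$, let $\mu_\tau:\Delta^N\to\Delta^2$ be the affine map sending $t$ to the masses which $\sum t_i\delta_{\xi_i}$ gives to the three arcs of $\tau$. We set
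$$\omega_\sigma=\sum_\tau\mu_\tau^*(\varphi\alpha).$$
A triangle contributes only if each of its arcs contains one of the $\xi_i$, so the sum is finite by Lemma \ref{median}(b). It is closed, compatible with faces and independent of the lift of $\sigma$.

At a given point, at most one term is nonzero by Lemma \ref{median}(a). Write $\mu_\tau=(\mu_0,\mu_1,\mu_2)$, so that $\mu_\tau^*\alpha=\d\mu_1\wedge\d\mu_2/\sqrt{\mu_0\mu_1\mu_2}$. By \eqref{fisher}, the Gram determinant of $\d\mu_1,\d\mu_2$ is $\mu_0\mu_1\mu_2$. Hence $\omega$ is tame.

Finally, for $N=2$, Lemma \ref{median}(b) gives $\int_{\Delta^2}\omega_\sigma=\frac34\ori(\xi_0,\xi_1,\xi_2)$, both sides being zero when two of the points coincide. The period is therefore $\frac34\cdot2|\chi(\Sigma)|$.
\end{proof}

\subsection{Arbitrary manifolds}\label{constant}
Without any geometry we can still use the forms of H.~Whitney \cite{whitney}. In this subsection norms refer to the Euclidean metric of $\Delta^N\subset\R^{N+1}$, whose volume is $\sqrt{N+1}/N!$.

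\begin{proposition}\label{whitney}
Let $a$ be a singular $m$-cocycle with $\|a\|_\infty\le1$. There is a unique simplicial $m$-form $\omega$ with constant coefficients whose integrals over $m$-simplices are the values of $a$. On an $N$-simplex it satisfies
$$|\omega_\sigma|^2\le\frac{(m!)^2}{m+1}\binom Nm.$$
\end{proposition}
\begin{proof}
Identify the simplicial $m$-cochains of $\Delta^N$ with $\Lambda^{m+1}(\R^{N+1})^*$. The coboundary becomes the exterior product with $\nu=\sum\d t_i$. The restriction of $a$ to the faces of $\sigma$ can therefore be written uniquely as $\nu\wedge\omega_\sigma/m!$ with $\omega_\sigma\in\Lambda^m(\nu^\perp)$. The identity
$$(\nu\wedge\omega_\sigma)(e_{i_0},\ldots,e_{i_m})=\omega_\sigma(e_{i_1}-e_{i_0},\ldots,e_{i_m}-e_{i_0})$$
shows that this is the condition required on the integrals. Compatibility with faces follows from uniqueness. Taking norms gives $(N+1)|\omega_\sigma|^2/(m!)^2\le\binom{N+1}{m+1}$.
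\end{proof}

These forms are not products of 1-forms in general. To multiply many of them we use an estimate on fermionic density matrices due to J.~S.~Bell and C.~N.~Yang \cite{bell,yang}, whose short proof we recall.

\begin{lemma}\label{yang}
For each $m$ there is $K_m$ such that $|\omega\wedge\eta|^2\le K_mN^{\lfloor m/2\rfloor}|\omega|^2|\eta|^2$ for all $N$, all $\omega\in\Lambda^m\mathbb C^N$ and all $\eta\in\Lambda^*\mathbb C^N$.
\end{lemma}
\begin{proof}
For $I\subset\{1,\ldots,N\}$, let $\omega_I$ be the contraction of $\omega$ with the basis vectors indexed by $I$, and let $L_I$ be the operator $\omega_I\wedge\cdot$. One has $\sum_{|I|=r}|\omega_I|^2=\binom mr|\omega|^2$ and
\begin{equation}\label{wick}
L_\emptyset^*L_\emptyset=\sum_I(-1)^{m-|I|}L_IL_I^*.
\end{equation}
Indeed, for $\omega=e_1\wedge\cdots\wedge e_m$, \eqref{wick} is the expansion of $\prod_{i\le m}(1-n_i)$, where $n_i$ projects onto the monomials containing $e_i$. By unitary invariance it holds for $\omega=v_1\wedge\cdots\wedge v_m$. Both sides are Hermitian in $\omega$, so the general case follows by polarizing in each $v_i$.

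Let $\kappa_m$ be the best constant in $|\omega\wedge\eta|^2\le\kappa_m|\omega|^2|\eta|^2$, so that $\kappa_0=1$. For odd $m$, dropping the negative terms of \eqref{wick} gives $\kappa_m\le\sum_{r\text{ even}}\binom mr\kappa_r$. For even $m>0$, the formula $m\omega=\sum_ie_i\wedge\omega_{\{i\}}$ and the Cauchy-Schwarz inequality give $\kappa_m\le N\kappa_{m-1}/m$. We conclude by induction.
\end{proof}

\section{Global cycles and cocycles}
From now on $M=M_1\times\cdots\times M_k$, $m_j=\dim M_j$ and $N=\sum m_j$.

\subsection{Gluing the triangulations}
A random triangulation induces unrelated triangulations on the different facets. As in \cite{b1}, real coefficients allow us to use it nevertheless, by averaging.

\begin{proposition}\label{glue}
If $P=\Delta^{m_1}\times\cdots\times\Delta^{m_k}$ has a triangulation with $T$ simplices of dimension $N$, then $\|M\|\le T\prod_j\|M_j\|$.
\end{proposition}
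\begin{proof}
Replace each $N$-simplex of the triangulation by the average of its $(N+1)!$ affine parametrizations, each counted with its orientation sign. The sum is a chain $c_0$ of norm $T$. Interior faces cancel, so each simplex of $\partial c_0$ lies in a facet of $P$, necessarily unique.

The group $G=\prod\mathfrak S_{m_j+1}$ acts affinely on $P$, and its orientation character $\epsilon$ is the product of the signatures. Set $c=\frac1{|G|}\sum_g\epsilon(g)g_*c_0$. This chain has norm at most $T$ and satisfies $g_*c=\epsilon(g)c$. Moreover $\int_c\eta=\int_P\eta$ for every $N$-form $\eta$.

Let $P_j$ be the product obtained by replacing $\Delta^{m_j}$ with $\Delta^{m_j-1}$, and let $\delta_{j,i}:P_j\to P$ be the inclusion of the $i$-th face in this factor. Write $\partial c=\sum_{j,i}(\delta_{j,i})_*c_{j,i}$. There is $g\in G$ with $g\circ\delta_{j,0}=\delta_{j,i}$ and $\epsilon(g)=(-1)^i$. Hence $c_{j,i}=(-1)^ic_{j,0}$.

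Let $z_j$ be a smooth fundamental cycle of $M_j$. Extending the product of maps multilinearly, we define $z=(z_1\times\cdots\times z_k)_*c$. By the preceding paragraph,
$$\partial z=\sum_j(z_1\times\cdots\times\partial z_j\times\cdots\times z_k)_*c_{j,0}=0.$$
If $\eta_j$ is a top degree form of integral 1 on $M_j$, then $\int_z\eta_1\wedge\cdots\wedge\eta_k=\prod\int_{z_j}\eta_j=1$. So $z$ is a fundamental cycle of $M$, and its norm is at most $T$ times the product of the norms of the $z_j$.
\end{proof}

\subsection{Multiplying the forms}
A singular simplex $\sigma$ of $M$ is a tuple $(\sigma_1,\ldots,\sigma_k)$ of singular simplices of the factors, all defined on the same standard simplex.

\begin{proposition}\label{multiply}
Let $\omega^j$ be a closed simplicial $m_j$-form on $M_j$, of period $w_j\ge0$. Suppose that every singular $N$-simplex of $M$ satisfies
$$\Big|\int_{\Delta^N}\omega^1_{\sigma_1}\wedge\cdots\wedge\omega^k_{\sigma_k}\Big|\le B.$$
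Then $B\|M\|\ge w_1\cdots w_k$. If the $\omega^j$ are tame, one can take $B=b_N$.
\end{proposition}
\begin{proof}
By Section \ref{forms}, the integral is a cocycle representing the cross product of the classes of the $\omega^j$. Its value on $[M]$ is $w_1\cdots w_k$, which gives the first assertion. If the forms are tame, Hadamard's inequality bounds the Fisher norm of their product by 1, so the integral is at most the Fisher volume of $\Delta^N$.
\end{proof}

\section{Estimation of the simplicial volume}

\begin{theorem}\label{main}
Let $M=M_1\times\cdots\times M_k$ be a product of closed oriented manifolds, with $m_j=\dim M_j$ and $N=\dim M$.
\begin{itemize}
\item[(i)] One always has
$$\|M\|\le\sqrt{\frac{N!}{N+1}}\prod_jb_{m_j}\|M_j\|\le\pi^N\sqrt{\frac{N!}{m_1!\cdots m_k!}}\prod_j\|M_j\|.$$
\item[(ii)] Suppose that each $M_j$ is either a hyperbolic surface, in which case we set $w_j=\frac32|\chi(M_j)|$, or a manifold of dimension at least 3 with sectional curvature at most $-1$, in which case we set $w_j=\vol(M_j)$. Then
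$$\|M\|\ge\frac{w_1\cdots w_k}{b_N}\ge\frac{\sqrt{N!}}{\pi^N}\,w_1\cdots w_k.$$
\item[(iii)] For each $m$ there are $c_m,C_m>0$ such that, whenever all the $M_j$ have dimension $m$,
$$c_m^k\,(k!)^{\lceil m/2\rceil/2}\prod_j\|M_j\|\le\|M\|\le C_m^k\,(k!)^{m/2}\prod_j\|M_j\|.$$
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) follows from Propositions \ref{prism} and \ref{glue} and from \eqref{bn}. Part (ii) follows from Propositions \ref{bary}, \ref{surface} and \ref{multiply} and from \eqref{bn}. The upper bound in (iii) comes from (i) and $(mk)!\le m^{mk}(k!)^m$.

For the lower bound in (iii), choose on $M_j$ a cocycle of norm at most 1 with value $\|M_j\|$, and let $\omega^j$ be the form given by Proposition \ref{whitney}. Applying Lemma \ref{yang} $k$ times, we see that Proposition \ref{multiply} holds with
$$B=\frac{\sqrt{N+1}}{N!}\left(K_mN^{\lfloor m/2\rfloor}\frac{(m!)^2}{m+1}\binom Nm\right)^{k/2}.$$
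Here $N=mk$, $N!\ge(N/e)^N$ and $\binom Nm\le N^m$. Hence $B\le c_m^{-k}N^{-k\lceil m/2\rceil/2}$ for some $c_m>0$ depending only on $m$, and it remains to use $N^k\ge k!$.
\end{proof}

\begin{corollary}\label{power}
Let $X$ be a closed oriented negatively curved manifold of dimension $m\ge2$. There are $c,C>0$ such that for all $k\ge1$,
$$c^k\,(k!)^{m/2}\le\|X^k\|\le C^k\,(k!)^{m/2}.$$
In particular, the exponent $m/2$ in Theorem \ref{main}(iii) is optimal for every $m\ge2$.
\end{corollary}
\begin{proof}
The upper bound is in (iii). For the lower bound, rescale the metric, or choose a hyperbolic one if $m=2$, and use (ii) together with $(mk)!\ge(k!)^m$.
\end{proof}

The same estimate then holds for any manifold which maps to such an $X$ with nonzero degree. I do not know whether it holds for every manifold of positive simplicial volume. By (iii), the growth is in any case faster than exponential.

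\subsection{The case of two factors}
For $k=2$, the forms of Section \ref{constant} show that the left inequality in \eqref{gromov} is never an equality, unless both sides vanish. The case where a factor is a surface is due to Bucher \cite{b1,b2}, and we reprove it for completeness.

\begin{theorem}\label{two}
If $M_1$ and $M_2$ have dimensions $m,n\ge2$, then
$$\|M_1\times M_2\|\ge\max\left(\frac32,\sqrt{\frac{(m+1)(n+1)}{m+n+1}}\right)\|M_1\|\,\|M_2\|.$$
\end{theorem}
\begin{proof}
Take $\omega^1,\omega^2$ as in the proof of Theorem \ref{main}(iii). Their degrees are complementary, so the norm of their product is at most the product of their norms. Proposition \ref{multiply} therefore holds with
$$B=\frac{\sqrt{N+1}}{N!}\,\frac{m!\,n!}{\sqrt{(m+1)(n+1)}}\binom Nm=\sqrt{\frac{m+n+1}{(m+1)(n+1)}}.$$
This expression decreases with $m$ and $n$, and it is less than $2/3$ for $m=n=3$.

It remains to obtain $B=2/3$ when $M_1$ is a hyperbolic surface. We take for $\omega^1$ the constant form of the cocycle $\ori$. We may assume that the points $\xi_0,\ldots,\xi_N$ are distinct: in general, $\ori$ is the average of the two cocycles obtained by separating equal points in increasing and in decreasing order of their indices. Relabelling the vertices only changes the sign of the integral, so we may also assume that the points are in cyclic order. Then
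$$\omega^1_{\sigma_1}=2\sum_{i<j}\Big(1-\frac{2(j-i)}{N+1}\Big)\d t_i\wedge\d t_j,$$
as one checks by integrating over each 2-face. The integral of $\d t_i\wedge\d t_j\wedge\omega^2_{\sigma_2}$ over $\Delta^N$ is $\pm n!/N!$ times the integral of $\omega^2_{\sigma_2}$ over the face omitting $i$ and $j$. Hence we can take
$$B=\frac2{N(N-1)}\sum_{i<j}\Big|1-\frac{2(j-i)}{N+1}\Big|=\frac{2\lfloor N^2/4\rfloor}{N(N-1)},$$
which is at most $2/3$ for $N\ge4$.
\end{proof}

By Bucher's computation for two surfaces, $3/2$ is the best constant independent of the dimensions.

\subsection{An example}
Let $M$ be a product of $k$ hyperbolic surfaces. Then
$$\prod_j\|M_j\|=2^k|\chi(M)|,\qquad b_2=2\pi,\qquad b_{2k}=\frac{(4\pi)^kk!}{(2k)!}.$$
Parts (i) and (ii) of Theorem \ref{main} become
$$\Big(\frac3{8\pi}\Big)^k\frac{(2k)!}{k!}\le\frac{\|M\|}{|\chi(M)|}\le(4\pi)^k\sqrt{\frac{(2k)!}{2k+1}}.$$
Since $2^k(k!)^2\le(2k)!\le4^k(k!)^2$ and $3/(4\pi)>1/5$, we obtain
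$$5^{-k}\,k!\,|\chi(M)|\le\|M\|\le(8\pi)^k\,k!\,|\chi(M)|.$$
By the proportionality principle \cite{gromov} and the Gauss-Bonnet formula, these inequalities hold for every closed oriented manifold covered by $(\mathbb H^2)^k$, including the irreducible ones.

\end{document}
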